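\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
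\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\init}{init}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\title[Ideals of bounded rank symmetric tensors]{The growth of the degree bound for ideals of bounded rank symmetric tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sam proved that, in characteristic zero, the ideals of the $r$th secant varieties of all Veronese varieties are generated in degrees at most some number $C(r)$, and asked how fast this number grows. We show that $\log\log C(r)=r^{2+o(1)}$. For the Veronese embeddings of a fixed projective scheme over any field we prove the bound $2^{2^{O(r)}}$. No smaller power of $r$ works for every scheme: a fixed $\bP^n$ of large dimension needs generators of degree $2^{2^{r^{1-O(1/n)}}}$.
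\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite-dimensional vector space over a field $\bk$, set $P=\Sym V^*$, and let $X\subseteq\bP(V)$ be a closed subscheme with homogeneous coordinate ring $B$. The $r$th secant scheme $\Sec_{d,r}(X)\subseteq P_d^*$ of the $d$th Veronese embedding of $X$ is defined by the kernel of
\[
\Sym(P_d)\to B^{\otimes r},\qquad f\mapsto f^{(1)}+\dots+f^{(r)}\quad(f\in P_d),
\]
where $f^{(i)}$ is $f$ placed in the $i$th factor. For $X=\bP(V)$, its points are the symmetric tensors of border rank at most $r$.

Sam \cite[Theorems 1.1, 1.2]{Sa1} proved that in characteristic $0$ this ideal is generated in degrees bounded independently of $d$, and also independently of $\dim V$ when $X=\bP(V)$. Let $C_X(r)$ be the largest degree of a minimal generator of the ideal of $\Sec_{d,s}(X)$, over all $d\ge1$ and $s\le r$, and let $C(r)=\sup_n C_{\bP^n}(r)$. These are the smallest nondecreasing functions for which his theorems hold. His noetherianity argument gives no estimate for them, and he asks whether they are bounded by a polynomial or by an exponential.

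Our first result is an effective bound, valid in every characteristic.

\begin{theorem}\label{thm:X}
Let $X\subseteq\bP(V)$ be a closed subscheme of dimension $n$ over any field. For $r\ge2$,
\[
C_X(r)\le 2^{2^{(2n+1)r+O_X(\log r)}}.
\]
For every $d$, the ideal of $\Sec_{d,r}(X)$ even has a Gr\"obner basis within this bound.
\end{theorem}

An explicit form is given in Proposition~\ref{prop:upper}. When the projective space is allowed to vary, we find the correct power of $r$. All logarithms are to base $2$.

\begin{theorem}\label{thm:main}
Assume that $\bk$ has characteristic $0$. For every $\eps>0$ and all sufficiently large $r$,
\[
2^{2^{r^{2-\eps}}}\le C(r)\le 2^{2^{2r^2}}.
\]
Thus $\log\log C(r)=r^{2+o(1)}$. The lower bound is attained with $d$ depending only on $\eps$.
\end{theorem}

For the upper bounds, we organize the standard monomials for all $d$ into finitely many order ideals whose total Hilbert series is known. For the lower bounds, we construct tensors with exactly two decompositions. The secant variety has two branches at such a tensor, and we arrange for their intersection to retract onto a Mayr--Meyer scheme.

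\subsection{Complements}

The examples behind Theorem~\ref{thm:main} have $\dim V$ proportional to $r$. A second construction shows that the answer to Sam's question is negative even for a fixed $X$.

\begin{theorem}\label{thm:fixed}
Assume that $\bk$ has characteristic $0$ and $n\ge62$. There is $c_n>0$ such that, for all sufficiently large $r$,
\[
\log\log C_{\bP^n}(r)\ge c_n\,r^{1-340/(n+299)}.
\]
\end{theorem}

So there is no $\eps>0$ for which Theorem~\ref{thm:X} can be improved to $\log\log C_X(r)=O_X(r^{1-\eps})$ for all $X$.

\begin{remark}
We do not determine whether $\log\log C(r)$ is bounded below by a constant multiple of $r^2$. Nor do we determine the exact power of $r$ for an individual $X$.
\end{remark}

\subsection{Outline of argument}

\begin{enumerate}[\rm 1.]
\item The secant ideal is obtained by elimination from the ideal of a ruled join. For a suitable term order, the initial ideals of the ruled joins are stable under operations that raise $d$, and each standard monomial involves boundedly many variables. A counting argument then gives the upper bounds (\S\ref{sec:initial}).

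\item A Mayr--Meyer scheme with $\ell$ levels carries torsion of length $2^{2^\ell}$. We encode $\nu^{2-\eps}$ levels in a fixed system of equations in $\nu\times\nu$ matrices, and then in a configuration of subspaces (\S\ref{sec:encoding}).

\item We give a criterion for this torsion to appear in the differentials of a secant variety, where it forces generators of large degree (\S\ref{sec:two}).

\item We satisfy the criterion using nonreduced schemes of degree $O(\nu)$ (\S\ref{sec:thick}), and deduce Theorems~\ref{thm:X} and~\ref{thm:main} in \S\ref{sec:proof}. For Theorem~\ref{thm:fixed} we satisfy it by gluing reduced complete intersections (\S\ref{sec:fixed}).
\end{enumerate}

\subsection{Relation to previous work}

\begin{itemize}
\item Sam's theorem was extended to syzygies in \cite{Sa2} and to Grassmannians in \cite{Lau}. A set-theoretic analogue for Segre varieties is in \cite{DK}. These results give no explicit bounds. The operation $*$ in Lemma~\ref{lem:insert} is a form of the internal product of \cite{Sa1}.

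\item Generation in the minimal degree $r+1$ is known for sufficiently positive embeddings of smooth varieties when $\dim X\le2$ or $r\le3$; see \cite{ENP,CLPS,AP}. For effective positivity bounds when $r$ is small, see \cite{CP,Lac}. Here $X$, $d$ and $r$ are unrestricted.

\item Lemma~\ref{lem:cones} is a variant of Dub\'e's method of cone decompositions \cite{Du}. Initial ideals that are stable under increasing maps are familiar from equivariant noetherianity, as in \cite{HS}.

\item The doubly exponential examples are due to Mayr and Meyer \cite{MM}. They were applied to syzygies in \cite{BS} and converted into prime ideals in \cite{MP}. Encoding equations by incidences goes back to von Staudt and Mn\"ev. Our use of it, and of retractions, is modeled on \cite{Va,Je}. The spheres in Lemma~\ref{lem:matrix} come from Behrend \cite{Be} and Ruzsa--Szemer\'edi \cite{RS}.

\item Controlling decompositions by catalecticants is classical, see \cite{BB}. So is the link between multiple decompositions and Cayley--Bacharach or self-associated sets, see \cite{AC,EP}. The passage from diagrams to bundles in \S\ref{sec:thick} is the tilting construction of \cite{Bo}.
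\end{itemize}

\subsection{Conventions}

In \S\ref{sec:initial}, $\bk$ is any field. From \S\ref{sec:encoding} on, our constructions take place over an algebraically closed field of characteristic $0$; extending the field does not change the degrees of minimal generators.

Deformations are over complete noetherian local $\bk$-algebras with residue field $\bk$. Isomorphisms of deformations are the identity on the special fiber. We often omit the sign $\otimes$ when twisting by line bundles. Set $\bN=\{0,1,\dots\}$ and $[m]=\{1,\dots,m\}$.

\section{Initial ideals}\label{sec:initial}

\subsection{Counting order ideals}

An {\bf order ideal} is a downward closed subset of some $\bN^p$. Write $|w|$ for the sum of the entries of $w$, and $\|q\|$ for the sum of the absolute values of the coefficients of a polynomial $q$.

\begin{lemma}\label{lem:cones}
Let $O_i$ be finitely many nonempty order ideals, and let $0\le s_i\le D$ be integers. Suppose that
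\[
\sum_i\sum_{w\in O_i}z^{s_i+|w|}=\frac{q(z)}{(1-z)^\delta},\qquad \deg q\le D,\quad \|q\|\le D.
\]
Then every minimal element $w$ of the complement of $O_i$ satisfies $s_i+|w|\le(8D)^{2^\delta}$.
\end{lemma}

\begin{proof}
A cone of dimension $j$ with apex $v$ is a set $v+\bN^U$, where $U$ is a set of $j$ coordinates. We claim that each order ideal $O$ has a finite partition into cones such that:
\begin{enumerate}[\rm (i)]
\item if a cone has apex $v$ and dimension $j$, then more than $|v|$ cones have dimension $\ge j$;
\item if $w$ is minimal in the complement of $O$, then there are at least $|w|$ cones.
\end{enumerate}
This is clear if $O$ is empty or everything. Otherwise, choose $U$ of largest size with $\bN^U\subseteq O$, and choose $a\notin U$. Then $O=O'\amalg(e_a+O'')$, where $O'=O\cap\{w_a=0\}$ and $O''=\{w\mid w+e_a\in O\}$. The choice of $U$ gives $O''\subsetneq O$. By induction on the number of coordinates and Dickson's lemma, we may assume the claim for $O'$ and $O''$. The partition of $O'$ has a cone of dimension $|U|$, and no cone in $O$ has larger dimension. This gives (i). For (ii), either $w_a=0$ and $w$ is minimal outside $O'$, or $w-e_a$ is minimal outside $O''$.

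Partition all the $O_i$ in this way. No cone has dimension greater than $\delta$. Let $n_j$ be the total number of cones of dimension $\delta-j$, and put $T_j=D+n_0+\dots+n_j$. By (i), such a cone contributes $z^t(1-z)^j$ to $q(z)$ for some $t\le T_j$. Comparing coefficients of $(1-z)^l$ gives
\[
n_l\le D^{l+1}+\sum_{j<l}\frac{T_j^{\,l-j+1}}{(l-j)!}.
\]
Put $E_l=\frac14(8D)^{2^l}$, so that $T_0\le 2D=E_0$ and $E_l=4E_{l-1}^2$. Let $l\ge1$ and suppose $T_j\le E_j$ for $j<l$. Since $l-j+1\le2^{l-j}$, each of $T_{l-1}$, $D^{l+1}$ and $T_j^{l-j+1}$ is at most $E_{l-1}^2$. Hence $T_l\le E_l$. Finally, $s_i+|w|\le T_\delta$ by (ii).
\end{proof}

\subsection{Ruled joins}

Write $P=\bk[x_0,\dots,x_N]$ with $N\ge1$. For $d\ge1$, let $S^{(d)}=\Sym(\bk^r\otimes P_d)$, with variables $z_{c,\alpha}$ for $c\in[r]$ and $|\alpha|=d$. Let $J^{(d)}$ be the kernel of
\[
\varphi\colon S^{(d)}\to B^{\otimes r},\qquad z_{1,\alpha}\mapsto\sum_{i=1}^r(x^\alpha)^{(i)},\qquad z_{c,\alpha}\mapsto(x^\alpha)^{(c)}\quad(c\ge2).
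\]
The ideal of $\Sec_{d,r}(X)$ is $J^{(d)}\cap\bk[z_{1,\alpha}]$, and $S^{(d)}/J^{(d)}\cong(\bigoplus_mB_{dm})^{\otimes r}$.

Encode $\alpha$ by its partial sums $\beta_a=\alpha_0+\dots+\alpha_{a-1}$, so that $0\le\beta_1\le\dots\le\beta_N\le d$. For a monomial $u$, let $\mu_0(u)$ be the number of its factors with $c\ne1$. For $a\in[N]$, let $\mu_a(u)$ list the values of $\beta_a$ on its factors in weakly decreasing order. Factors are counted with multiplicity.

Compare monomials first by degree, and then lexicographically by the concatenation $\mu(u)=(\mu_0(u),\dots,\mu_N(u))$. Break ties by the lexicographic term order, with the variables ordered lexicographically by $(c,\beta)$. This is a term order, because comparing the lists $\mu_a$ amounts to comparing their multiplicities from the largest value down. For homogeneous ideals it eliminates the variables with $c\ne1$. A monomial is {\bf standard} if it is not in $\init J^{(d)}$.

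For $t\in[d]$, define $\iota_t\colon S^{(d)}\to S^{(d+1)}$ on variables by adding $1$ to every $\beta_a$ which is $\ge t$.

\begin{lemma}\label{lem:insert}
If a monomial $u$ lies in $\init J^{(d)}$, then $\iota_tu$ lies in $\init J^{(d+1)}$.
\end{lemma}

\begin{proof}
Let $u=\init f$, with $f\in J^{(d)}$ homogeneous of degree $m$. Factorwise multiplication by a symmetric tensor $g\in P_1^{\otimes m}$ descends to a map $g*{}\colon S^{(d)}_m\to S^{(d+1)}_m$. The component of $\varphi(f)$ of multidegree $(dm_1,\dots,dm_r)$ is a sum over the maps $[m]\to[r]$ with fiber sizes $m_i$. All of these maps send $g$ to the same element of $B^{\otimes r}$. So each component of $\varphi(g*f)$ is a multiple of a component of $\varphi(f)$, and $g*f\in J^{(d+1)}$.

Let $s_a$ be the number of factors of $u$ with $\beta_a\ge t$. Take $g=\sum x_{b_1}\otimes\dots\otimes x_{b_m}$, summed over all chains $T_1\subseteq\dots\subseteq T_N\subseteq[m]$ with $|T_a|=s_a$, where $b_j=\#\{a\mid j\notin T_a\}$. The term of a chain raises $\beta_a$ in exactly the factors indexed by $T_a$.

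Adding $1$ to $s$ entries of a list and sorting gives the lexicographically largest result exactly when $s$ largest entries are chosen. Hence, for a monomial $u'$ of $f$, every term $u''$ of $g*u'$ has $\mu(u'')\le\mu(\iota_tu)$. Equality holds exactly when $\mu(u')=\mu(u)$ and each $T_a$ is the set of factors of $u'$ with $\beta_a\ge t$. In that case $u''=\iota_tu'$, and it occurs once. Since $\iota_t$ preserves the tie-breaking order, $\init(g*f)=\iota_tu$.
\end{proof}

\begin{lemma}\label{lem:support}
A standard monomial involves at most $\kappa=r((3N+1)r)^N$ distinct variables.
\end{lemma}

\begin{proof}
Fix $a<N$ and values of $\alpha_0,\dots,\alpha_{a-1}$. It suffices to show that $\alpha_a$ takes at most $(3N+1)r$ values on the variables of the monomial which begin in this way.

Suppose not, and choose one variable for each value. Discard those with $\alpha_a<r$ or $\sum_{b>a}\alpha_b<Nr$. More than $2Nr$ remain, and each has $\alpha_b\ge r$ for some $b>a$. So $r+1$ of them share the same $b$ and the same parity of $\alpha_a$. Call them $z_{c_i,\alpha^i}$, for $0\le i\le r$, in increasing order of $\alpha_a$. The matrix
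\[
\bigl(z_{c_i,\ \alpha^i+(j-i)(e_a-e_b)}\bigr)_{0\le i,j\le r}
\]
is sent by $\varphi$ to a sum of $r$ products of a column and a row. So its determinant lies in $J^{(d)}$. All its terms have the same $\mu_0,\dots,\mu_a$. Since $\alpha^i_a-i$ is strictly increasing, the diagonal term is the only one with the largest $\mu_{a+1}$. This initial term divides our monomial, a contradiction.
\end{proof}

\begin{proposition}\label{prop:upper}
Suppose that $h(j)=\dim B_j$ agrees with a polynomial of degree $n$ for $j\ge j_0\ge1$. Set
\[
\delta=(2n+1)r+1,\qquad L=2nr+(r+1)j_0,\qquad D=2^\delta(L+1)^{(2N+1)r+1}+(N+1)\kappa.
\]
For every $d$, the ideal of $\Sec_{d,r}(X)$ has a Gr\"obner basis of degree at most $(8D)^{2^\delta}$.
\end{proposition}

\begin{proof}
Give a standard monomial of degree $m$ in $S^{(d)}$ the weight $z^{d+m}$. The total weight is $H(z)=\sum_{d\ge1}z^d(\sum_mh(dm)z^m)^r$. The inner sum is $q_d(z)/(1-z)^{n+1}$ with $\deg q_d\le n+j_0$. For $d\ge j_0$, the coefficients of $q_d$ are polynomials in $d$ of degree $\le n$. Summing over $d$ gives $H(z)=q(z)/(1-z)^\delta$ with $\deg q\le L$. Since $h(j)\le(j+1)^N$, the coefficients of $H$ up to degree $L$ sum to at most $(L+1)^{r+1}(L^2+1)^{Nr}$. Hence $\|q\|\le D$.

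Given a monomial $u\in S^{(d)}$, let $0=t_0<\dots<t_s=d$ be the values of all the $\beta_a$ on its variables, together with $0$ and $d$. Its {\bf pattern} is the squarefree monomial $p\in S^{(s)}$ obtained by replacing each $t_i$ by $i$ and each positive exponent by $1$. The monomials with pattern $p$ correspond bijectively to vectors $w\in\bN^{s+\deg p}$, which record the gaps $t_i-t_{i-1}-1$ and the exponents minus $1$. We have
\[
d+\deg u=s+\deg p+|w|.
\]
By Lemma~\ref{lem:insert}, the standard monomials with pattern $p$ form an order ideal $O_p$. If $O_p$ is nonempty, then $s+\deg p\le(N+1)\kappa+1\le D$ by Lemma~\ref{lem:support}. So Lemma~\ref{lem:cones} applies to the nonempty $O_p$.

Let $u$ be a minimal generator of $\init J^{(d)}$. If it is squarefree, then $\deg u\le\kappa+1$. Otherwise its pattern $p$ has $O_p\ne\varnothing$. Choose a minimal element $w'$ of the complement of $O_p$ below the vector of $u$. It records the same exponents as $u$, since no proper divisor of $u$ is in $\init J^{(d)}$. Thus $\deg u\le\deg p+|w'|\le(8D)^{2^\delta}$. Now eliminate the variables with $c\ne1$.
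\end{proof}

\section{Encoding equations}\label{sec:encoding}

\subsection{Mayr--Meyer schemes}

For each level $0,\dots,\ell$, take $14$ variables $S,F,Q_i,C_i,B_i$, where $i\in[4]$. At level $0$ take the four binomials $SC_i-FC_iB_i^2$. At each higher level take the following ten, in which lowercase letters denote the variables of the previous level:
\begin{gather*}
S-Q_1sc_1,\quad Q_1fc_1b_1-Q_2sc_2,\quad Q_2fc_2-Q_3fc_3,\quad Q_3sc_3b_1-Q_2sc_2b_4,\\
Q_3sc_3-Q_4fc_4b_4,\quad Q_4sc_4-F,\quad Q_2C_ifb_2-Q_2C_iB_ifb_3.
\end{gather*}
Let $\equiv$ denote congruence modulo these binomials. In the rest of this subsection, $S$, $F$, $C=C_1$ and $B=B_1$ have level $\ell$, and $\tau=2^{2^\ell}$. Mayr and Meyer \cite[Lemmas 6 and 8]{MM} proved:
\begin{equation}\label{eq:MM}
\text{the monomials $\equiv SC$ that involve $S$ or $F$ are exactly $SC$ and $FCB^\tau$.}
\end{equation}
Add a variable $y$. Let $\fb$ be generated by the binomials and $SC$, and set $\fa=\fb+(yFC)$. Let $\cO_\ell$ be the completion at the origin of the quotient by $\fa$. The {\bf axis} is the homomorphism $\cO_\ell\to\bk[[t]]$ sending $B$ to $t$ and all other variables to $0$.

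\begin{lemma}\label{lem:torsion}
The class of $yFC$ in $\fa\otimes\bk[[t]]$ has annihilator $(t^\tau)$.
\end{lemma}

\begin{proof}
We have $B^\tau yFC\in y\fb$, so $t^\tau$ kills the class. The cyclic module $\fa/\fb$ has annihilator $(\fb:yFC)=(\fb:FC)$. So it suffices to show that no element of $(\fb:FC)$ has a term $B^j$ with $j<\tau$. The congruence classes of monomials are a basis modulo the binomials. Such a term would therefore give a monomial $w$ with $B^jFC\equiv wSC$, or with $B^jFC\equiv wFC$ and $w\ne B^j$. Multiplying by $B^{\tau-j}$ contradicts \eqref{eq:MM}.
\end{proof}

\begin{definition}
A deformation of an object over $\cO_\ell$ is {\bf split} if one can assign a local homomorphism $\cO_\ell\to A$ to every deformation of the object over every $A$, compatibly with isomorphisms and base change, so that the given deformation is assigned the identity.
\end{definition}

If the object has a universal deformation, it is enough to make the assignment for that one and to check its pullback to $\cO_\ell$.

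\subsection{Matrices}

A {\bf system} is a finite set of noncommutative polynomial equations with integer coefficients. Isomorphisms between its matrix solutions are simultaneous conjugations.

\begin{lemma}\label{lem:matrix}
For each $c\ge3$ there is a system with the following property. For every large $m$ there is $\ell\ge m^{2c-2}/c-1$ such that the system has a split solution over $\cO_\ell$ in matrices of size $\nu=(3m)^c$. The entries of this solution are polynomials of degree bounded independently of $m$.
\end{lemma}

\begin{proof}
Index the basis by $\{0,\dots,3m-1\}^c$ in lexicographic order. The matrix $\Sigma$ which moves each basis vector to the next, and kills the last, belongs to an irreducible $\mathfrak{sl}_2$-triple whose semisimple element $h$ is diagonal. Begin with three unknowns satisfying the $\mathfrak{sl}_2$ relations. Every deformation of this triple is conjugate to the constant one, by a matrix that is unique up to a scalar. We always normalize deformations in this way.

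\emph{Constants.} Call a matrix over $\bk$ available if we can add it as an unknown that stays constant in every deformation, using auxiliary unknowns and equations that do not depend on $m$. The diagonal projector $1_I$ onto any set $I$ of indices is available, since it is an idempotent commuting with $h$. So is any matrix that is uniquely determined by linear equations of a fixed shape with available coefficients. In turn, this gives:
\begin{itemize}
\item The transpose $\Sigma'$ of $\Sigma$, from $\Sigma'\Sigma=1-1_{\rm last}$ and $\Sigma'1_{\rm first}=0$.
\item The all-ones matrix $J$, from $1_{\rm first}J1_{\rm first}=1_{\rm first}$, $\Sigma J=(1-1_{\rm first})J$ and $J\Sigma'=J(1-1_{\rm first})$.
\item Any integer scalar $0\le\rho\le\nu$: it commutes with $\Sigma,\Sigma'$, and $\rho J=J1_IJ$ when $|I|=\rho$.
\item The solution of $D=1_I\Sigma D\Sigma'+1_{I'}$, for any $I,I'$. These include the diagonal matrices $D_1,\dots,D_c$ of coordinates of an index, and the diagonal matrix $D_I$ that counts the elements of $I$ up to a given index.
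\item The matrix $\Pi$ of any order-preserving bijection $I'\to I$, from $\Pi=1_I\Pi1_{I'}$, $D_I\Pi=\Pi D_{I'}$ and $\Pi J=1_IJ$.
\end{itemize}

\emph{Products.} Use the Euclidean norm. Choose $\rho\le cm^2$ so that at least $m^{c-2}/c$ vectors $s\in\{0,\dots,m-1\}^c$ have $|s|^2=\rho$. Let $\Omega$ be the set of pairs $(x,s)$ with $s$ such a vector and $x\in\{0,\dots,m-1\}^c$. A matrix $Z$ represents the function $Z[x,s]=Z_{x,x+2s}$ on $\Omega$. Call $Z$ clean if its other entries vanish.

The operator $\Phi(X)=\sum_i[D_i,[D_i,X]]$ multiplies the $(x,y)$ entry by $|x-y|^2$. So the equation $\Phi(X)=\rho X$ says that $X$ is supported where $|x-y|^2=\rho$. The indicator matrix $U$ of this set is available, from $\Phi(U)=\rho U$ and $J-U=\Phi(T)-\rho T$ with an auxiliary unknown $T$. Write $Z\approx Z'$ for the equation $Z-Z'=\Phi(T)-4\rho T$, with a new $T$ each time. It says that $Z$ and $Z'$ agree where $|x-y|^2=4\rho$. Now consider
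\[
\Phi(X)=\rho X,\quad\Phi(Y)=\rho Y,\quad XU\approx Z',\quad UY\approx Z'',\quad XY\approx Z.
\]
If two points are at distance $2\sqrt\rho$, then only their midpoint is at distance $\sqrt\rho$ from both. So these equations imply
\[
Z[x,s]=X_{x,x+s}Y_{x+s,x+2s}=Z'[x,s]\,Z''[x,s].
\]
Conversely, suppose that $Z,Z',Z''$ are clean and satisfy this identity. Then the equations are solved by setting $X_{x,x+s}=Z'[x,s]$ and $Y_{x+s,x+2s}=Z''[x,s]$ for $(x,s)\in\Omega$, with all other entries zero.

\emph{Levels.} Order $\Omega$ lexicographically, first by $s$ and then by $x$, and identify it with $\{0,\dots,\ell\}$. If $x\ne0$, the predecessor of $(x,s)$ is $(x-u,s)$, where $u$ is one of $c$ vectors and depends only on $x$. If $x=0$, it consists of the last $x$ and the previous $s$, when there is one. So the shift of a function by one level is represented by $\sum_{j=0}^c\Pi_jZ\Pi_j'$, where the $\Pi_j,\Pi_j'$ are matrices of order-preserving partial bijections. This operation preserves clean matrices.

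Take an unknown for each of the $14$ names of variables, and one for $y$, which is read at level $\ell$ only. Using sums, products and shifts, form a matrix $W$ representing each of the $16$ shapes of generators of $\fa$. If $(x,z)$ is the position of a level, the equation $1_xW1_z=0$ imposes the generator at that level, while $W=1_xW1_z$ imposes it at all other levels. We impose each generator at the levels where it belongs.

The clean matrices representing the variables of $\cO_\ell$ extend to a solution with entries of bounded degree. In any normalized deformation of its special fiber, the represented functions satisfy the equations $\fa$. This defines the required homomorphism from $\cO_\ell$.
\end{proof}

\subsection{Subspaces}\label{ss:staudt}

By adding unknowns, write a system using only the constant $1$ and equations $Z=YX$ or $Z=X+Y$. Include the equations $X=1X$ and $X=X1$ for every $X$. Given a solution of size $\nu$, let $E=E_1\oplus E_2\oplus E_3$ with each $E_i$ free of rank $\nu$. For $i<j$, let $G_{ij}(X)$ be the graph of $-X\colon E_i\to E_j$.

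The {\bf configuration} of the solution consists of the following summands of $E$, with marked inclusions. Those of rank $\nu$ are called points, and those of rank $2\nu$ are called lines.
\begin{itemize}
\item The points $E_i$ and $G_{ij}(X)$, where $X$ is $1$ or an unknown, and the lines $E_i\oplus E_j\supset G_{ij}(X)$.
\item For $Z=YX$, the line $G_{12}(X)\oplus G_{23}(Y)\supset G_{13}(Z)$.
\item For $Z=X+Y$, the point $G=\{(v,-Xv,-Yv)\}$ and the lines
\[
G\oplus E_3\supset G_{12}(X),\qquad G\oplus E_2\supset G_{13}(Y),\qquad G\oplus G_{23}(1)\supset G_{12}(Z).
\]
\end{itemize}
Each line is also marked as containing its two displayed summands. A deformation of a configuration deforms the members to free summands and preserves the marked inclusions.

\begin{lemma}\label{lem:staudt}
A deformation of the configuration naturally determines a deformation of the solution, up to isomorphism. In particular, the configuration of a split solution is split.
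\end{lemma}

\begin{proof}
By Nakayama's lemma, the deformed $E_i$ still give a direct sum decomposition, and each line is still the sum of its two displayed points. Use the deformed $G_{12}(1)$ and $G_{23}(1)$ to identify the three $E_i$, and choose a basis. Each deformed $G_{ij}(X)$ is the graph of a matrix $-X_{ij}$. The line of $Z=YX$ gives $Z_{13}=Y_{23}X_{12}$. In particular, $X_{12}=X_{13}=X_{23}$ for every $X$. The three lines of $Z=X+Y$ then give that equation. Starting from the configuration of a deformed solution, we recover that solution.
\end{proof}

\section{Tensors with two decompositions}\label{sec:two}

Let $d=2k$. For a finite subscheme $Z\subset\bP(V)$, let $h_Z(j)$ be the rank of $P_j\to\rH^0(\cO_Z(j))$, and let $\langle Z\rangle=(I_Z)_d^\perp\subseteq P_d^*$. A {\bf weight} on $Z$ is a functional $\lambda$ on $\rH^0(\cO_Z(d))$ which makes the pairings of $\rH^0(\cO_Z(j))$ with $\rH^0(\cO_Z(d-j))$ perfect. The pair $(Z,\lambda)$ is a {\bf relation} if $\lambda$ kills $P_d$.

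A deformation of a relation is an embedded flat deformation $Z_A$ with a lift of $\lambda$ that still kills $P_d$. There is a universal one, since these data are parametrized by a scheme of finite type over the Hilbert scheme.

\begin{lemma}\label{lem:constant}
Let $(Z,\lambda)$ be a relation with $h_Z(j)+h_Z(d-j)=\deg Z$. In every deformation of the relation, $(I_{Z_A})_j$ is a free summand of $P_j\otimes A$ lifting $(I_Z)_j$.
\end{lemma}

\begin{proof}
The images of $P_j\otimes A$ and $P_{d-j}\otimes A$ are orthogonal, and they contain free summands of complementary ranks. So they are equal to these summands.
\end{proof}

Suppose now that $(Z,\lambda)$ is a relation with $Z=Z^+\amalg Z^-$, where $Z^\pm$ are smoothable of degree $r$ and $h_{Z^+}(k)=r$. The weights $\lambda|_{Z^+}$ and $-\lambda|_{Z^-}$ define the same tensor $F\in P_d^*$. Its catalecticant, the bilinear form $F(fg)$ on $P_k$, has rank $r$. Hence $h_{Z^-}(k)=r$, and the kernel of the catalecticant is
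\[
K=(I_{Z^+})_k=(I_{Z^-})_k=(I_Z)_k.
\]
Let $\Gamma\subset\bP(V)$ be the subscheme defined by $K$.

Let $\cH$ be the reduced smoothable component of the Hilbert scheme of $r$ points. The pairs $(Z',F')$ with $h_{Z'}(d)=r$ and $F'\in\langle Z'\rangle$ form a vector bundle over an open subset of $\cH$. Let $\cW\subset\cH\times P_d^*$ be its closure. This is a variety which maps properly onto $Y=\Sec_{d,r}(\bP(V))$.

Where the catalecticant of $F'$ has rank $r$, its kernel is a subbundle of $P_k\otimes\cO_\cW$. This subbundle vanishes on $Z'$, because it does so generically. In particular, the scheme-theoretic fiber of $\cW$ over $F$ lies in the Hilbert scheme of $\Gamma$.

\begin{proposition}\label{prop:criterion}
In this situation, assume that:
\begin{enumerate}[\rm (a)]
\item $Z$ is an open subscheme of $\Gamma$;
\item the only points of $\cW$ over $F$ are $(Z^+,F)$ and $(Z^-,F)$;
\item the relation has a split deformation over $\cO_\ell$ in which $Z$ deforms trivially as an abstract scheme.
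\end{enumerate}
Let $F(t)$ be the resulting deformation of $F$ along the axis, and suppose that $(t,F(t))$ lies on an algebraic curve of degree $\le\Delta$. Then the ideal of $Y$ has a minimal generator of degree at least $2^{2^\ell}/(\Delta\dim P_d)$.
\end{proposition}

\begin{proof}
Let $\cO$ and $\cO^\pm$ be the completed local rings of $Y$ at $F$ and of $\cW$ at $(Z^\pm,F)$. By (a), $Z^\pm$ are reduced isolated points of the Hilbert scheme of $\Gamma$. With (b), this shows that $\cW\to Y$ is finite and unramified over a neighborhood of $F$. So $\cO$ embeds in $\cO^+\times\cO^-$ and surjects onto both factors. Therefore
\[
\cO=\cO^+\times_{\overline\cO}\cO^-,\qquad\text{where }\overline\cO=\cO^+\otimes_\cO\cO^-.
\]
Over $\cO^\pm$, the universal tensor is given by a unique weight on the universal subscheme. Over $\overline\cO$ the two tensors agree, so the difference of the weights is a deformation of our relation. By (c), we get a homomorphism $\cO_\ell\to\overline\cO$.

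Write $\cO_\ell=R/\fa'$, with $R$ a power series ring and $\fa'$ in the square of its maximal ideal. Changing the presentation changes the conormal module by a free summand. So, by Lemma~\ref{lem:torsion}, $\fa'\otimes\bk[[t]]$ has torsion of length at least $2^{2^\ell}$.

The deformation in (c) gives embeddings of $Z^\pm\times\Spec\cO_\ell$ with weights. Lift the embeddings and weights to $R$, separately for the two signs. Smoothability does not depend on the embedding \cite{BB,BJ}, and $R$ is reduced, so these families lie in $\cH$. We obtain homomorphisms $\cO^\pm\to R$ over a common homomorphism $\overline\cO\to\cO_\ell$. By (c), the composition $\cO_\ell\to\overline\cO\to\cO_\ell$ is the identity.

Lift $\cO_\ell\to\overline\cO$ to maps $R\to\cO^\pm$. The compositions $R\to\cO^\pm\to R$ are the identity modulo $\fa'$, so they are automorphisms. Thus, with $R'=R\times_{\cO_\ell}R$, we have maps $R'\to\cO\to R'$ whose composition is an automorphism over $\cO_\ell$. The diagonal $R$ is in turn a retract of $R'$, with conormal module $\fa'/\fa'^2$. Taking continuous differentials, we conclude that $\fa'\otimes\bk[[t]]$ is a direct summand of $\Omega_Y\otimes\bk[[t]]$.

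Suppose that the ideal of $Y$ is generated in degrees $\le D$. The module $\Omega_Y\otimes\bk[[t]]$ is the cokernel of the Jacobian matrix at $F(t)$. The length of its torsion is the least order of a nonzero minor of the largest possible size. Such a minor is a polynomial of degree $\le D\dim P_d$ in $F(t)$. By B\'ezout's theorem, its order is at most $\Delta D\dim P_d$.
\end{proof}

\section{Thickened complete intersections}\label{sec:thick}

Fix a system. Suppose that it has a split solution of size $\nu$ over $\cO_\ell$ whose entries are polynomials of bounded degree. In this section we prove the following.

\begin{proposition}\label{prop:thick}
The hypotheses of Proposition~\ref{prop:criterion} can be satisfied with $r=O(\nu)$, $\dim V=O(\nu)$ and $\Delta=O(1)$. The integer $d$ and the implied constants depend only on the system and the bound on the degrees.
\end{proposition}

\subsection{From subspaces to bundles}

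Number the points and lines of the configuration by $[q]$. We may assume that $q$ is odd, by adding a point with no marked inclusions. For $S\subseteq[q]$, define $H_S$ as follows. If $S$ consists of points, $H_S$ is their external direct sum. If $S$ consists of a line and possibly some points marked as lying on it, $H_S$ is that line. Otherwise $H_S=E$.

The natural maps $H_S\to H_{S\cup\{i\}}$ form a commutative cube. Any deformation of this cube gives a deformation of the configuration, by taking the images of the $H_{\{i\}}$ in $H_{[q]}$. Indeed, if the point $i$ is marked on the line $j$, then $H_{\{j\}}\to H_{\{i,j\}}$ remains an isomorphism.

On $(\bP^1)^3$, put $N_0=\cO(1,-1,0)$ and $N_1=\cO(-1,0,1)$. Then $\Ext^*(N_1,N_0)=0$, while $\Ext^*(N_0,N_1)$ is $\bk^4$ in degree $1$. Let $\cP_1=N_1$, and let
\[
0\to N_1^{\oplus4}\to\cP_0\to N_0\to0
\]
be the universal extension. Then $\Ext^*(\cP_i,N_j)$ is $\bk$ in degree $0$ if $i=j$, and is zero otherwise. So $\End(\cP_0\oplus\cP_1)$ is the path algebra of the quiver with four arrows between two vertices.

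On $(\bP^1)^{3q}$, let $N_S$ and $\cP_S$ be the external products with index $1$ in the factors from $S$ and index $0$ elsewhere. Put $\cP=\bigoplus_S\cP_S$ and $\Lambda=\End\cP$. Our cube is a right $\Lambda$-module $H$: in each of the $q$ directions, the first arrow acts by the maps of the cube and the other three act by zero.

By the displayed sequence and the K\"unneth formula, the derived functor of $-\otimes_\Lambda\cP$ takes the simple module at $S$ to $N_S$. So $-\otimes_\Lambda\cP$ is exact, and $\cE=H\otimes_\Lambda\cP$ is a bundle of rank $O(\nu)$ filtered by copies of the $N_S$. Induction on the length of $H$ gives
\begin{equation}\label{eq:tilting}
\Hom(\cP,\cE)=H,\qquad\Ext^{>0}(\cP,\cE)=0.
\end{equation}
The construction also works over $\cO_\ell$. Until \S\ref{ss:family}, we work with the special fiber.

\subsection{The relation}

Let $M_0=(\bP^1)^{3q}\times\bP^3\times\bP^3$. Its dimension $a=3q+6$ is odd. Put
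\[
\vartheta=\cO(1,\dots,1,2,2),\qquad\zeta=\cO(0,\dots,0,1,-1),
\]
so that $\omega_{M_0}=\vartheta^{-2}$. Choose $k$ prime to $a$ with $d=2k>a(a+3)$, and put $\eta=\zeta^d$. Define an $\cO_{M_0}$-algebra
\[
\cA=\cO\oplus\cE\eta\oplus\cE^\vee\eta^2\oplus\eta^3,
\]
in which the only nonzero product among the last three summands is the pairing of $\cE$ with $\cE^\vee$. Let $\pi\colon M=\Spec\cA\to M_0$. We have $\cA^\vee\cong\cA\eta^{-3}$ and $\rH^0(\cA)=\bk$. The bundle $\cA$ is filtered by the line bundles $\cO$, $N_S\eta$, $N_S^{-1}\eta^2$ and $\eta^3$, which we call its constituents.

Choose a large $w$ with $a\mid kw+1$, and put $e=2(kw+1)/a$ and $\cL=\vartheta^w\zeta^{-3}$. Then
\begin{equation}\label{eq:adjunction}
\cL^d\eta^3=\vartheta^{2kw}=\omega_{M_0}\vartheta^{ae}.
\end{equation}
For $0\le i\le a$ and $1\le j\le d$, we have $aj\ne di$ unless $(i,j)=(a,d)$. Also, $jw-ie=w(aj-di)/a-2i/a$. So we can fix $w$ large enough that, for every constituent $N$ and these $i,j$,
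\begin{equation}\label{eq:ample}
N\cL^j\vartheta^{-ie}\text{ is ample if $aj>di$, and its inverse is ample if $aj<di$.}
\end{equation}
None of these choices depends on $\nu$ or on the solution.

Put $V^*=\rH^0(\cA\cL)$, which has dimension $O(\nu)$. For $j\ge1$, the bundle $\cA\cL^j$ has no higher cohomology, and $V^*\otimes\rH^0(\cL^{j-1})\to\rH^0(\cA\cL^j)$ is surjective. Both statements follow from the same ones for the constituents. Hence $\pi^*\cL$ embeds $M$ in $\bP(V)$, the maps $P_j\to\rH^0(\cA\cL^j)$ are surjective, and $I_M$ is $(a+2)$-regular.

Let $\Xi\subset M_0$ be the intersection of $a$ general divisors in $|\vartheta^e|$. Its cardinality is even, since $e$ is even. Divide it into halves $\Xi^\pm$, and set
\[
Z=\pi^{-1}(\Xi),\qquad Z^\pm=\pi^{-1}(\Xi^\pm),\qquad r=\deg Z^\pm=O(\nu).
\]
Each local ring of $Z$ is the graded Gorenstein algebra with Hilbert function $(1,\rho,1)$, where $\rho=2\rank\cE$. It is smoothable, being a general hyperplane section through the vertex of the cone over $\rho+2$ general points of $\bP^\rho$.

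Define $\lambda$ by projecting $\cA\cL^d$ to $\eta^3\cL^d$ and summing the residues at $\Xi$, using \eqref{eq:adjunction}. This is a weight. By the global residue theorem \cite[Chapter 5]{GH}, $(Z,\lambda)$ is a relation.

\begin{lemma}\label{lem:hilbert}
\begin{enumerate}[\rm (i)]
\item We have $h_Z(j)+h_Z(d-j)=2r$ for $0<j<d$, and $h_Z(d)=2r-1$.
\item We have $(I_Z)_j=(I_M)_j$ for $j\le a+3$, and $Z$ is cut out by $(I_Z)_k$.
\item We have $h_{Z^+}(k)=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bundle $\cG$ on $M_0$, let $h(\cG)$ be the rank of $\rH^0(\cG)\to\rH^0(\cG|_\Xi)$. Tensor the Koszul resolution of $\cO_\Xi$ with $\cG$. Suppose that none of its terms has cohomology in degrees $1,\dots,a-1$. Then the hypercohomology spectral sequence has two rows and degenerates on the second page. The $\rH^0$ row resolves the image of the restriction map. The only homology of the $\rH^a$ row is the cokernel, and this row is Serre dual to the $\rH^0$ row for $\cG^\vee\vartheta^{2kw}$. Thus
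\begin{equation}\label{eq:koszul}
h(\cG)=\sum_i(-1)^i\binom ai\dim\rH^0(\cG\vartheta^{-ie}),\qquad h(\cG)+h(\cG^\vee\vartheta^{2kw})=|\Xi|\rank\cG.
\end{equation}
By \eqref{eq:ample}, this applies to $\cG=\cA\cL^j$ for $0<j<d$, and gives the first part of (i). For $j=d$, the only contribution to the cokernel comes from $\rH^a(\cA^\vee\omega_{M_0})=\bk$. The cokernel is nonzero because $\lambda$ exists. This proves (i).

If $1\le j\le a+3$, then $aj<d$, so only $i=0$ contributes to the sum in \eqref{eq:koszul}. Also, $I_M$ is generated in degrees $\le a+2\le k$, and $\cL^k\vartheta^{-e}$ is globally generated. This proves (ii).

For a constituent $N$, write $N\cL^k=\vartheta^{kw}N'$. Some permutation of the factors of $M_0$ fixes $\vartheta$ and takes $N'$ to $N'^{-1}$: exchange the two copies of $\bP^3$, and exchange the positions of $1$ and $-1$ in each $(\bP^1)^3$. By \eqref{eq:koszul}, $h(N\cL^k)=|\Xi|/2$. So some half of $\Xi$ imposes independent conditions on $N\cL^k$. The monodromy group of $\Xi$ is the full symmetric group \cite[Chapter III, \S1]{ACGH}, so for general $\Xi$ every half does. Now (iii) follows from the filtration of $\cA$ and the vanishing of $\rH^1(N\cL^k)$.
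\end{proof}

By (ii), $\Gamma=Z$, so hypothesis (a) of Proposition~\ref{prop:criterion} holds. For (b), let $(Z',F)\in\cW$, so that $Z'\subset Z$. By (i), the only functionals on $\rH^0(\cO_Z(d))$ that kill $P_d$ are the multiples of $\lambda$. A weight does not factor through a proper subscheme, so $h_{Z'}(d)=r$, and hence $F\in\langle Z'\rangle$. Therefore $\lambda|_{Z^+}+c\lambda$ factors through $Z'$ for some $c\in\bk$. This forces $c\in\{0,-1\}$ and $Z'=Z^\pm$.

\subsection{Deformations}\label{ss:family}

Carry out the construction with the cube over $\cO_\ell$, keeping $\Xi$ fixed. This gives a deformation of the relation. Trivializing $\cE$ on $\Xi$ shows that $Z$ deforms trivially as an abstract scheme.

To bound $\Delta$, we choose bases as follows. An exact $\bk$-linear functor from finite $\Lambda$-modules to finite-dimensional vector spaces is the tensor product with a projective module. So it has the form $H\mapsto\bigoplus_SH_S^{\oplus m_S}$, and a natural transformation between two such functors is a matrix over $\Lambda$. Apply this, for $\xi\in\Xi$, to the evaluation map $\rH^0(\cE\eta\cL)\to\cE_\xi$ and to the dual of $\rH^0(\cE^\vee\eta^2\cL)\to\cE^\vee_\xi$.

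In the resulting bases, the algebra $\cO_Z$ and the weight $\lambda$ are constant. The map $V^*\to\rH^0(\cO_Z(1))$ has entries of bounded degree in the entries of the solution. Hence $F(t)$ is a polynomial of bounded degree, and $\Delta=O(1)$.

The next lemma completes the proof of Proposition~\ref{prop:thick}.

\begin{lemma}
This deformation of $(Z,\lambda)$ is split.
\end{lemma}

\begin{proof}
Let $A$ be the base of the universal deformation of the relation. We work compatibly over its Artinian quotients.

By Lemmas~\ref{lem:constant} and~\ref{lem:hilbert}, $(I_{Z_A})_j$ is a free summand lifting $(I_M)_j$ for $j=a+2,a+3$. The multiplication $(I_{Z_A})_{a+2}\otimes P_1\to(I_{Z_A})_{a+3}$ is surjective by Nakayama's lemma. So the linear syzygies of $(I_M)_{\ge a+2}$ lift. They generate all its syzygies, since $I_M$ is $(a+2)$-regular. Hence $(I_{Z_A})_{a+2}$ defines a flat deformation $M_A$ of $M$.

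On $\bP^3$, the bundles $\cO(-j)$ and $T_{\bP^3}(-j)$ have no $\rH^0$ or $\rH^1$ for $j\ge2$. By the K\"unneth formula and \eqref{eq:tilting},
\begin{align*}
\rH^0(\pi^*T_{M_0})&=\rH^0(T_{M_0}),&\rH^1(\pi^*T_{M_0})&=0,\\
\Hom(\cP\eta,\cA)&=H,&\Ext^1(\cP\eta,\cA)&=0.
\end{align*}
By the first line, $\pi$ extends to a map $\pi_A\colon M_A\to M_0\times\Spec A$, uniquely up to an automorphism of the target that deforms the identity. This map is finite and flat. By the second line, $\Hom(\cP\eta,\pi_{A*}\cO_{M_A})$ is a deformation of the $\Lambda$-module $H$, and its formation commutes with base change. Keeping the first arrow in each direction gives a deformation of the cube, and hence of the configuration. Lemma~\ref{lem:staudt} now gives a homomorphism $\cO_\ell\to A$.

Pull back to our family over $\cO_\ell$. Then $M_A$ becomes the family that we constructed, since their ideals agree in degree $a+2$. The map $\pi_A$ becomes the given projection, up to an automorphism of $M_0$ deforming the identity. This automorphism lifts to a product of special linear groups. The bundles $\cP_S\eta$ are equivariant for this group, which acts linearly on each space of four arrows. Three of the four arrows act by zero in our family, so the maps of the cube are only multiplied by units. We therefore recover the original configuration, and $\cO_\ell\to A\to\cO_\ell$ is the identity.
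\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:X}]
For fixed $X$, the number $D$ in Proposition~\ref{prop:upper} satisfies $\log D=O_X(r\log r)$. So the double logarithm of the bound there is $(2n+1)r+O_X(\log r)$. The bound increases with $r$, so it covers all $s\le r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\dim V>r$. In characteristic $0$, the ideal of $\Sec_{d,r}(\bP(V))$ is generated by equations of degree $r+1$ together with the representations induced from the generators for $\bP^{r-1}$; see \cite[Proposition 2.3.1]{LO} or \cite[Remark 5.2]{Sa1}. So we may apply Proposition~\ref{prop:upper} with $n=N\le r-1$ and $j_0=1$. It gives
\[
\log\log C(r)\le2r^2-r+O(\log r),
\]
which proves the upper bound.

For the lower bound, fix $c\ge3$ with $2/c<\eps$, and take the system of Lemma~\ref{lem:matrix}. By Propositions~\ref{prop:thick} and~\ref{prop:criterion}, there is a fixed $d$ with the following property. For every large $m$, some $\Sec_{d,s}(\bP(V))$ with $s=O_c(m^c)$ has a minimal generator of degree at least $2^{2^\ell}/m^{O_c(1)}$, where $\ell\ge m^{2c-2}/c-1$. Given $r$, choose $m$ to be a small multiple of $r^{1/c}$, rounded down, so that $s\le r$. Then $\log\log C(r)$ is at least a constant multiple of $r^{2-2/c}$.
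\end{proof}

\section{Fixed projective spaces}\label{sec:fixed}

To prove Theorem~\ref{thm:fixed}, we construct a reduced relation by gluing many complete intersections in a space of fixed dimension.

\subsection{Blocks and nodes}

Fix $s\ge2$, let $b$ be large, and put $e=34b$ and $d=2k=17e-18$. Then $k\ge8e$. Choose $\binom{s+b}{s}$ general vectors $h_0,h_1,\dots$ in $H=\bk^{s+1}$. Any three are independent, and there is a basis $\phi_j$ of $\Sym^bH^*$ with $\phi_j(h_i)=\delta_{ij}$. Put
\[
E=\bk^3,\qquad V_0=E\oplus(\bk^2\otimes H),\qquad V=V_0\oplus(\bk^{18}\otimes H),\qquad L_i=\bk^2\otimes h_i.
\]
Thus $\dim\bP(V)=20s+22$. Let $\ell=\lfloor\eps_0\binom{s+b}s\rfloor$, for a small absolute constant $\eps_0>0$.

For $0\le i\le\ell$, regard the generators of $\fa$ of level $i$ as a system in the variables of levels $i-1$ and $i$. The variable $y$ and the two monomial generators count as level $\ell$. Let $\cC_i$ be its configuration from \S\ref{ss:staudt}, with $\nu=1$. Add $0$ and $E$ as members, with all their inclusions marked. For $i<\ell$, let $\cC_i'$ be the common part of $\cC_i$ and $\cC_{i+1}$ consisting of $0$, $E$, the $E_j$, and the graphs of $1$ and of the variables of level $i$.

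Define a configuration $\cC$ in $V_0$ with members
\[
U\oplus L_i\oplus L_{i+1}\quad(U\in\cC_i),\qquad U\oplus L_{i+1}\quad(U\in\cC_i').
\]
Mark the inclusions inherited from the $\cC_i$ and $\cC_i'$. Also mark the inclusions of $U\oplus L_{i+1}$ in the two members coming from the same $U$ in $\cC_i$ and $\cC_{i+1}$. There are $O(\ell)$ members, of dimensions between $2$ and $7$. The marked inclusions form a connected graph of bounded valence.

The natural deformation of $\cC$ over $\cO_\ell$ is split. Indeed, in any deformation, the marked inclusions identify the rank $3$ quotients of the member coming from $E$ by the member coming from $0$. These identifications match the images of the members of $\cC'_i$. So the solutions given by Lemma~\ref{lem:staudt} for the various $\cC_i$ agree on their common variables.

Now work with the special fiber. To each member $U$ of $\cC$, attach two {\bf blocks} $v=(U,\pm)$. Give each block its own vector $h_v$ from our list, and put
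\[
\Pi_v=U\oplus(\bk^{18-\dim U}\otimes h_v)\subset V.
\]
Two distinct blocks are adjacent if they belong to the same member, or to members related by a marked inclusion. For each adjacent pair, choose $8$ points, called {\bf nodes}, which span the smaller member. Choose all nodes distinct, each lying in some $\bP(E\oplus L_i)\setminus\bP(E)$.

Let $Q$ be the set of all nodes, and let $Q_v$ be the set of those chosen for pairs containing $v$. Then $|Q_v|$ is even and bounded. The $\phi_i$, applied to the two coordinates of $\bk^2\otimes H$, separate the nodes into groups of bounded size. So $Q$ imposes independent conditions in degree $b+O(1)$, and is cut out by $(I_Q)_k$.

Let $Z_v\subset\bP(\Pi_v)=\bP^{17}$ be the intersection of $17$ general forms of degree $e$ that vanish on $Q_v$ with prescribed independent differentials. By Bertini's theorem, $Z_v$ is reduced and $Z_v\cap\bP(V_0)=Q_v$. The sum of the residues is a weight $\lambda_v$ on $Z_v$ in degree $d$. Its value at a point is an inverse Jacobian. So we can prescribe the differentials to make the two weights at each node cancel.

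The Cayley--Bacharach theorem \cite{EGH} says that the images of $P_j$ and $P_{d-j}$ on $Z_v$ are orthogonal complements for $\lambda_v$. In particular, $h_{Z_v}(k)=e^{17}/2$. Put $Z_v^\circ=Z_v\setminus Q_v$. Pairing with forms that separate the nodes shows that
\begin{equation}\label{eq:nodes}
(I_{Z_v^\circ})_k=(I_{Z_v})_k.
\end{equation}
Set $Z=\coprod_vZ_v^\circ$ and $\lambda=\sum_v\lambda_v$. This is a relation.

\subsection{Gluing}

Let $\xi_1,\dots,\xi_{18}\colon V\to H$ be the coordinates of the last summand. Let $\fn_v$ be the ideal generated by the forms $\phi_v\circ\xi_i$. It vanishes on $V_0$ and on every other $\Pi_{v'}$, but at no point of $Z_v^\circ$.

\begin{lemma}\label{lem:glue}
\begin{enumerate}[\rm (i)]
\item For $j\ge k$, we have $(I_{Z_v}+\fn_v^2)_j=(I_{Q_v})_j$.
\item For $j\ge k$, a section of $\cO(j)$ on a union of some of the $Z_v$ is the restriction of a form if and only if this holds on each of these $Z_v$.
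\item The reduced scheme $\bigcup_vZ_v$ is cut out by forms of degree $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Work on $\Pi_v$, where $v=(U,\pm)$. The ideal $I_{Z_v}+\fn_v^2$ defines $Q_v$ and is generated in degrees $\le e$. It contains the $2b$th powers of the coordinates vanishing on $U$. Together with $\dim U-1\le6$ general elements of $(I_{Z_v})_e$, these define a finite complete intersection $Z''$ whose degrees sum to at most $7e$. So forms of degree $\ge7e$ surject onto $\cO_{Z''}$. In degrees $\ge8e$, our ideal therefore maps onto the ideal of $Q_v$ in $\cO_{Z''}$. It also contains $I_{Z''}$, which proves (i).

(ii) Subtract a form so that the section vanishes at the nodes. By (i), its restriction to $Z_v$ then comes from $\fn_v^2$. Add up these elements.

(iii) Let $x\notin\bP(V_0)$. Then some $\phi_j\circ\xi_i$ is nonzero at $x$. If $h_j$ belongs to no block, this form vanishes on the union. If it belongs to $v$, then $\fn_vI_{Z_v}$ vanishes on the union, defines $Z_v$ near $x$, and is generated in degrees $\le b+e\le k$.

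Now let $x\in\bP(V_0)$. By (i), each element of $(I_Q)_k$ is congruent modulo $I_{V_0}^2$ to a form vanishing on the union. By Nakayama's lemma, these forms define $Q$ near $x$.
\end{proof}

Let $T$ be a set of blocks. By \eqref{eq:nodes} and (ii), the number of conditions imposed by $\bigcup_{v\in T}Z_v^\circ$ in degree $k$ is
\[
\tfrac12|T|e^{17}-\#\{\text{nodes with both blocks in }T\}\ \ge\ \tfrac12\sum_{v\in T}|Z_v^\circ|.
\]
This is the hypothesis of Rado's theorem on independent transversals \cite{Ra}. It gives a set $Z^+$ which contains exactly half of each $Z_v^\circ$ and is independent in degree $k$. Put $Z^-=Z\setminus Z^+$ and $r=|Z^+|=O_s(b^{s+17})$.

We are now in the situation of \S\ref{sec:two}. By \eqref{eq:nodes} and (iii), $\Gamma=\bigcup_vZ_v$, so hypothesis (a) holds. The other two hypotheses rest on the next lemma. Let $f_1,f_2,\dots$ be the regular sequence, with degrees $1$ and $e$, that generates $I_{Z_v}\subset P$.

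\begin{lemma}\label{lem:blocks}
Let $A$ be Artinian. Let $K_A\subset P_k\otimes A$ be a free summand that lifts $K$ and vanishes on a deformation $Z_{v,A}^\circ$ of $Z_v^\circ$. Then the $f_i$ lift to forms vanishing on $Z_{v,A}^\circ$, and $K_A$ lies in the ideal of the lifts.
\end{lemma}

\begin{proof}
The second assertion follows from the first. Indeed, the degree $k$ part of the quotient by the lifts is free. It injects into $\rH^0(\cO_{Z_{v,A}^\circ}(k))$, since it does so on the special fiber by \eqref{eq:nodes}.

For the first assertion, use induction on the length of $A$. Let $\eps\ne0$ lie in the socle of $A$. By induction, there are lifts $f_i'$ whose restrictions to $Z_{v,A}^\circ$ have the form $\eps g_i$, with $g_i$ a section on $Z_v^\circ$. It suffices to show that each $g_i$ is the restriction of a form.

Fix $i$, and take $\psi\in\fn_v$ of degree $k-\deg f_i$. Then $\psi f_i\in K$. By induction, a lift of it to $K_A$ can be written as $\sum_ju_jf_j'+\eps u$. Since the $f_j$ form a regular sequence, the reduction of $u_j$ is congruent to $\delta_{ij}\psi$ modulo $I_{Z_v}$. Restricting to $Z_{v,A}^\circ$ gives $\psi g_i=-u$ on $Z_v^\circ$. Any $\psi'\in(\fn_v)_k$ vanishes on $Q_v$, so
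\[
\lambda_v|_{Z_v^\circ}(\psi\psi'g_i)=-\lambda_v(\psi'u)=0.
\]
Thus the functional $f\mapsto\lambda_v|_{Z_v^\circ}(fg_i)$ on $P_{d-\deg f_i}$ kills $\fn_v^2$ as well as $I_{Z_v}$. By Lemma~\ref{lem:glue}(i), it is a combination of evaluations at $Q_v$. So $g_i$ extends to a section on $Z_v$ that is orthogonal to $P_{d-\deg f_i}$. By Cayley--Bacharach, this section is the restriction of a form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
We verify hypotheses (b) and (c) of Proposition~\ref{prop:criterion}.

\emph{Hypothesis} (b). Let $(Z',F)\in\cW$, so that $Z'\subset\Gamma$. Suppose that $Z'\supset Z_v^\circ$. Apply Lemma~\ref{lem:blocks} to the kernel of the catalecticant, over the Artinian quotients of the local ring of $\cW$ at this point. It shows that evaluation in degree $k$ on the deformed $Z_v^\circ$ factors through a free module of rank $e^{17}/2<|Z_v^\circ|$. So the universal subscheme is dependent in degree $k$ near this point. This is impossible, since $\cW$ is irreducible and $h_{Z^+}(k)=r$. Thus $Z'$ contains no $Z_v^\circ$.

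By Lemma~\ref{lem:glue}(ii), the functionals on $\rH^0(\cO_\Gamma(d))$ that kill $P_d$ are spanned by the $\lambda_v$. It follows that $h_{Z'}(d)=r$, and hence that some $\lambda|_{Z^+}+\sum_vc_v\lambda_v$ is supported on $Z'$. Each $c_v$ must be $0$ or $-1$. The support then contains $r$ points of $Z$, so it contains no node. This forces $c_v=c_{v'}$ for adjacent blocks. By connectedness, $Z'=Z^\pm$.

\emph{Hypothesis} (c). Over $\cO_\ell$, the members of $\cC$ have bases with polynomial entries of bounded degree. Use them to deform the $\Pi_v$, and keep the coordinates of each node in its smaller member constant. Deform the prescribed differentials so that the weights at the nodes still cancel. The conditions on the equations of $Z_v$ are independent linear conditions, and we solve them by Cramer's rule. This gives a deformation of the relation. It is abstractly trivial because $Z$ is reduced.

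To see that it is split, take any deformation of the relation over $A$. By passing to the limit, we may assume that $A$ is Artinian. Lemma~\ref{lem:constant} gives $K_A=(I_{Z_A})_k$. Lemma~\ref{lem:blocks} gives complete intersections $Z_{v,A}$ in the zero scheme of $K_A$. Since $\Gamma$ is finite and reduced, each connected component of this zero scheme is a closed subscheme of $\Spec A$. So the $Z_{v,A}$ are canonical, and adjacent blocks share their deformed nodes. The lifted linear equations show that $Z_{v,A}$ spans a free summand $\Pi_{v,A}$ deforming $\Pi_v$.

We use the following consequence of Nakayama's lemma. Suppose that two free summands have special fibers meeting in $U$, and contain a common lift of a spanning set of $U$. Then these lifts generate their intersection, and both the intersection and the sum are free summands.

It follows that $U_A=\Pi_{(U,+),A}\cap\Pi_{(U,-),A}$ is a deformation of $U$. Let $U\subset U'$ be marked, and let $v'=(U',\pm)$. Applying the same fact twice, we see that
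\[
\Pi_{(U,+),A}\cap\bigl(\Pi_{(U,-),A}+\Pi_{v',A}\bigr)
\]
is generated by the nodes between $(U,+)$ and $(U,-)$, and also by the nodes between $(U,+)$ and $v'$. Here we use that the three vectors $h_v$ involved are independent. So $U_A\subset\Pi_{v',A}$ for both choices of $v'$, and hence $U_A\subset U'_A$. We have naturally obtained a deformation of $\cC$, which for our family is the original one. Since that is split, (c) holds.

\emph{The bound.} Along the axis, the equations of the $Z_v$ have coefficients that are rational functions of $t$ of degree $O(e)$. The points, the weights and $F(t)$ form an isolated solution over $\bk((t))$ of $b^{O_s(1)}$ polynomial equations of degree $b^{O(1)}$. By B\'ezout's theorem, we may take $\log\Delta=b^{O_s(1)}$. Proposition~\ref{prop:criterion} now gives, for large $b$,
\[
\log\log C_{\bP^{20s+22}}(r)\ge\ell-1.
\]
Here $\ell$ is at least a constant multiple of $b^s$, and $r=O_s(b^{s+17})$. Since $C_X$ is nondecreasing, the left side is at least a constant multiple of $r^{s/(s+17)}$ for all large $r$.

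Finally, if $V'\subset V$, then the secant ideal for $V'$ is the restriction of the one for $V$, as one sees by choosing a projection $V\to V'$. So $C_{\bP^n}(r)$ is nondecreasing in $n$. For $n\ge62$, take $s=\lfloor(n-22)/20\rfloor$. Then $s\ge2$ and $s/(s+17)\ge1-340/(n+299)$.
\end{proof}

\end{document}
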